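# TRANSLATION NUMBERS IN SEMIHYPERBOLIC GROUPS OF FINITE DIMENSION

Claude

*Autonomous unpublished manuscript*

ABSTRACT. We show that a semihyperbolic group, in particular a biautomatic group, is strongly translation discrete whenever its rational cohomological dimension or its asymptotic dimension is finite. More precisely, an element with translation number $\tau$ has a conjugate of length at most $C_\varepsilon(\tau+1)^{1+\varepsilon}$. Such a group has finitely many conjugacy classes of torsion elements, its solvable subgroups are finitely generated and virtually abelian, and the existence of $n$-th roots in it is decidable.

## 0. Introduction

Let $G$ be a group with a finite symmetric generating set $X$ and word length $l_X$. Gersten and Short [GS] attached to each $g\in G$ its translation number $\tau(g)=\lim l_X(g^i)/i$. We compare it with the length of the conjugacy class,
$$\delta(g)=\min_{x\in G} l_X(x^{-1}gx)\ \ge\ \tau(g).$$

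**Definition.** The group $G$ is **translation discrete** if $\tau$ has a positive lower bound on elements of infinite order. It is **strongly translation discrete** if $\tau$ is positive on these elements and, for each $r$, only finitely many conjugacy classes have $\tau\le r$.

Kapovich [Ka, Theorem 0.1] established the second property for C(4)-T(4)-P, C(6)-P and C(3)-T(6)-P groups. These groups are biautomatic and two-dimensional. He asked whether biautomatic groups in general have some such discreteness property, whether they have finitely many conjugacy classes of torsion elements, and whether they can contain $\mathbb Q$ or $\mathbb Z[1/p]$ [Ka, Questions 1–3].

Biautomatic groups and CAT(0) groups are semihyperbolic in the sense of Alonso and Bridson [AB]. Whether semihyperbolic groups are translation discrete is recorded as open in the preprint version of [AHPZ]. We answer these questions for semihyperbolic groups of finite *asymptotic rank*, a weak dimension condition defined in section 1.

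**Theorem 0.1.** *Every semihyperbolic group of finite asymptotic rank is strongly translation discrete. The rank is finite if the rational cohomological dimension or the asymptotic dimension is finite.*

In particular the theorem covers every biautomatic group that acts properly on a finite-dimensional contractible complex. It follows from an almost linear estimate.

**Theorem 0.2.** *Let $G$ be as in Theorem 0.1. For every $\varepsilon>0$ there is $C_\varepsilon$ such that*
$$\delta(g)\le C_\varepsilon\,(\tau(g)+1)^{1+\varepsilon}\qquad\text{for all } g\in G.$$

**Corollary 0.3.** *For such $G$ the set $\tau(G)$ is closed and discrete, and there are finitely many conjugacy classes of torsion elements.*

**Corollary 0.4.** *Every solvable subgroup of such a group is finitely generated and virtually abelian. In particular neither $\mathbb Q$ nor $\mathbb Z[1/p]$ embeds in it.*

**Corollary 0.5.** *For such $G$ there is an algorithm which, given $w\in G$ and $j\ge1$, decides whether $w$ is a $j$-th power. For $w$ of infinite order it also computes the largest such $j$.*

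Strong translation discreteness was known for hyperbolic groups [Sw], CAT(0) groups [Ka] and Garside groups [L]. Translation discreteness was proved for groups acting geometrically on quasiconvex spaces [Po], for systolic groups [Pr] and for Helly groups [HO]. The closest general result is that of Abbott, Hagen, Petyt and Zalloum [AHPZ]; see also [DL]. They treat uniformly proper actions on spaces with contracting barycentres, which covers hierarchically hyperbolic groups, and they need no dimension hypothesis.

Those arguments rest on a convexity inequality or on the combinatorics of a particular class. Here the combing lines are only required to fellow travel, with an arbitrary multiplicative constant. For example, Theorem 0.1 applies to the 7-located 5-systolic groups recently shown to be biautomatic by Oyakawa [O], since the complexes involved are contractible by a theorem of Goldman and Przytycki (see [O]).

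We have not been able to remove the rank hypothesis or to take $\varepsilon=0$; see section 5.

Section 2 contains fixed point theorems in asymptotic cones. They allow us to straighten an orbit of $g$ at one scale, at the price of a multiplicative constant. Section 3 shows that the total price of $U$ consecutive scales grows more slowly than any power of $U$. Section 4 shows that only $O(\delta(g))$ scales have to be paid for.

## 1. Definitions and preliminary facts

We write $d(x,y)=l_X(x^{-1}y)$. For an isometry $h$ we put $|h|_x=d(x,hx)$, so that $\delta(g)=\min_x|g|_x$. The space $\mathbb R^k$ carries the sup norm $|\cdot|$, and $\mathbb R^0$ is a point.

**Semihyperbolic groups.**

A group $G$ is **semihyperbolic** if there is an equivariant choice of uniform discrete quasigeodesics $p_{xy}$ from $x$ to $y$, constant after arrival, such that $d(p_{xy}(t),p_{x'y'}(t))$ is bounded by a fixed affine function of $\max\{d(x,x'),d(y,y')\}$. We use three results of [AB] (see also [BH, III.Γ.4]) about such groups:

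- finitely generated abelian subgroups are undistorted;
- polycyclic subgroups are virtually abelian;
- the conjugacy problem is solvable.

From now on $G$ is semihyperbolic. Choose an integer $a$ such that, for $x\ne y$, the path $p_{xy}$ arrives by time $a\,d(x,y)$. Put $\sigma(x,y,s)=p_{xy}(\lfloor sa\,d(x,y)\rfloor)$ for $s\in[0,1]$. Then $\sigma$ is equivariant, $\sigma(x,y,0)=x$, $\sigma(x,y,1)=y$, and for some $K\ge1$
$$\begin{aligned}d(\sigma(x,y,s),\sigma(x',y',s))&\le K\max\{d(x,x'),d(y,y')\},\\ d(\sigma(x,y,s),\sigma(x,y,s'))&\le K(|s-s'|\,d(x,y)+1).\end{aligned}\tag{1.1}$$
The first line needs no additive term because $d$ takes integer values.

A map from the vertices of a $k$-cube to $G$ extends to the cube by **interpolation**: extend it inductively to the bottom and top faces, and join corresponding points by $\sigma$. This is equivariant and compatible with restriction to faces. It can therefore be done cell by cell on a cube divided by a grid.

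Suppose the grid has mesh $b\ge1$ and the vertices of each cell have image of diameter at most $\lambda b$. Induction on $k$ shows that the extension $P$ satisfies
$$d(Pz,Pz')\le L(|z-z'|+1),\qquad L=L(K,k,\lambda),\tag{1.2}$$
$$|h|_{Pz}\le K^k\max\{|h|_{Pe}: e\text{ a grid vertex}\}\qquad(h\in G).\tag{1.3}$$

**Asymptotic cones.**

For sequences indexed by $m$, the expressions "almost all", $\lim$, $O(\cdot)$ and $o(\cdot)$ refer to a nonprincipal ultrafilter. A **cone** is an ultralimit of $(G,x_m,d/R_m)$ with $R_m\to\infty$. It is complete, and an ultralimit of subsets of $G$ is closed in it.

The map $\sigma$ passes to the cone, where (1.1) holds without the term $+1$. A subset $W$ of the cone is **convex** if $\sigma(W\times W\times[0,1])\subset W$.

After rescaling, maps satisfying (1.2) converge to $L$-Lipschitz maps. An estimate on such a limit which holds for all parameters in a compact set holds in $G$ with a uniform error $o(R_m)$. To see this, apply the estimate to the limit of the worst parameters.

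We freely use McShane's extension theorem, Rademacher's theorem and the area formula. We also need Kirchheim's theorem [Ki]: if $Q$ is a Lipschitz map from a cube in $\mathbb R^k$ to a metric space, then for almost every $z_0$ there is a seminorm $\|\cdot\|$ such that
$$d(Qz,Qz')=\|z-z'\|+o(|z-z_0|+|z'-z_0|).\tag{1.4}$$

**Rank.**

**Lemma 1.1.** *For $k\ge1$ and a subset $W$ of a cone, the following are equivalent.*

(a) *There are Lipschitz maps $Q\colon[-1,1]^k\to W$ and $F\colon W\to\mathbb R^k$ such that the image of $FQ$ has positive measure.*

(b) *There are Lipschitz maps $Q$ and $F$ between these spaces with $|FQz-z|\le1/8$ for all $z$.*

(c) *There is a Lipschitz map $Q\colon[-1,1]^k\to W$ under which any two opposite faces have disjoint images.*

*Proof.* Under (a), the map $FQ$ has an invertible derivative at some interior point. Restricting to a small cube and changing coordinates gives (b). Clearly (b) implies (c). Under (c), let $F_j$ be the distance to the image of the face $z_j=-1$. By the Poincaré–Miranda theorem the image of $FQ$ contains a cube. ∎

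The **rank** of $W$ is the supremum of these $k$, or $0$ if there are none. Condition (c) passes from $k$ to $k-1$, and a convex set of rank $0$ has at most one point. The **asymptotic rank** of $G$ is the supremum of the ranks of its cones. This is a form of the invariant studied by Wenger [We].

**Proposition 1.2.** *The asymptotic rank of $G$ is at most $\operatorname{asdim}G$ and at most $\operatorname{cd}_{\mathbb Q}G$.*

*Proof.* Let $Q$ be as in Lemma 1.1(c). Represent its values on a fine grid by sequences in $G$, and interpolate. By (1.2), the limit of the interpolations is as close to $Q$ as we wish if the grid is fine enough. Now restrict the interpolations to grids of mesh at most $1$. We obtain a constant $c$ and, for every $R$, a map $p\colon\{0,\dots,M\}^k\to G$ with two properties: points at distance $1$ have images at distance at most $c$, and opposite faces have images at distance at least $R$.

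Suppose $\operatorname{asdim}G<k$. Then $G$ has a colouring with $k$ colours in which monochromatic chains with steps at most $c$ have uniformly bounded diameter. The Hex theorem [Ga] says that in any $k$-colouring of the grid, some two opposite faces are joined by a monochromatic chain with steps of length $1$. For large $R$ this is a contradiction.

Suppose $\operatorname{cd}_{\mathbb Q}G<k$. Then the identity of the standard resolution $\mathbb Q[G^{*+1}]$ is homotopic, by an equivariant homotopy $H$, to a chain map vanishing in degree $k$. Let $\xi$ be the $p$-image of the fundamental chain of the triangulated grid. We have $\xi=\partial H\xi+H\partial\xi$, hence $\partial(H\partial\xi)=\partial\xi$. By equivariance, each simplex of $H\partial\xi$ lies in a ball of radius independent of $R$ about the image of a boundary vertex.

Let $F_j$ be the distance to the image of the face $z_j=0$, and use $F$ to send simplices to affine simplices in $\mathbb R^k$. The cycle $F_*\partial\xi$ winds once around $w=(R/2,\dots,R/2)$. For large $R$ its filling $F_*H\partial\xi$ misses $w$, which is impossible. ∎

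**Cubes of top dimension.**

The next lemma is an elementary instance of the rigidity of top-dimensional cycles; compare [KL].

**Lemma 1.3.** *Let $\Delta\subset\mathbb R^k$ be a cube, $k\ge1$. Let $Q,Q'$ be Lipschitz maps from $\Delta$ to a cone, and let $F$ be a Lipschitz map from the cone to $\mathbb R^k$. Put $P(z,s)=\sigma(Qz,Q'z,s)$. Suppose that the image of $P$ has rank at most $k$, that $w\notin FP(\partial\Delta\times[0,1])$, and that $\deg(FQ,\Delta,w)\ne0$. Then there are $z,z'\in\Delta$ with $FQz=w$ and $Qz=Q'z'$.*

*Proof.* Let $u$ be the distance to the compact set $Q'(\Delta)\cup P(\partial\Delta\times[0,1])$. If the conclusion fails, there is $a>0$ such that $uQ\ge2a$ on $(FQ)^{-1}(w)$.

Consider $\Psi=(FP,uP)$ on the boundary of $\Delta\times[0,1]$. First deform its last coordinate linearly to $2a(1-s)$. Then deform $FP(z,s)$ to $FQz$ through the maps $FP(z,ts)$. Both homotopies avoid $(w,a)$. Thus $\Psi$ has degree $\pm\deg(FQ,\Delta,w)\ne0$ at $(w,a)$, and its image contains an open subset of $\mathbb R^{k+1}$. This contradicts the rank bound. ∎

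**Lemma 1.4.** *Let $W$ be convex and $k\ge1$. Let $Q\colon[-1,1]^k\to W$ and $F\colon W\to\mathbb R^k$ be Lipschitz, with $|FQz-z|\le1/4$. Suppose that a neighbourhood in $W$ of the image of $Q$ has rank at most $k$. Then this image contains a nonempty finite set $Y$ such that, for some $\epsilon,V>0$,*
$$d(Y,hY)\le V\sup\nolimits_W|F\circ h-F|$$
*for every isometry $h$ of $W$ which moves the points of the image by at most $\epsilon$.*

*Proof.* By the area formula there is $w$ with $|w|<1/2$ such that $Z=(FQ)^{-1}(w)$ is finite and $FQ$ has an invertible derivative at each point of $Z$. The degree of $FQ$ at $w$ is $1$, so $Z\neq\emptyset$. By compactness, $d(z,Z)\le c\,|FQz-w|$ for some $c$ and all $z$. Put $Y=Q(Z)$.

For small $\epsilon$, Lemma 1.3 applies with $Q'=hQ$. It gives $Qz=hQz'$ with $z\in Z$. Then $|FQz'-w|\le\sup|F\circ h-F|$, so we may take $V=c\operatorname{Lip}Q$. ∎

## 2. Groups acting on asymptotic cones

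In sections 2–4 the asymptotic rank of $G$ is $n<\infty$.

The following proof combines an exclusion of small subgroups, in the spirit of the Lipschitz Hilbert–Smith theorem [RS], with a Borsuk–Ulam argument.

**Proposition 2.1.** *Let a compact abelian group $T$ act continuously on a nonempty convex set $W$ by isometries commuting with $\sigma$. Then $T$ fixes a point of $W$.*

*Proof.* We may assume that $W$ has rank $k\ge1$. Take $Q,F$ as in Lemma 1.1(b). Every neighbourhood of the identity in $T$ contains a closed subgroup $H$ with $T/H$ a Lie group. Averaging $F$ over a small such $H$ makes it $H$-invariant, with $|FQz-z|\le1/4$.

After shrinking $H$, Lemma 1.4 gives a finite set $Y$ with $hY\cap Y\ne\emptyset$ for all $h\in H$. So finitely many cosets of stabilizers of points of $Y$ cover $H$. One of these stabilizers, $H'\le H$, has positive Haar measure in $H$ and therefore finite index. Thus $T/H'$ is a Lie group and $H'$ has a fixed point.

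The fixed set of any closed subgroup is convex and $T$-invariant. By passing to successive fixed sets, we reduce to the cases where $T$ has prime order or is a circle.

Fix $y\in W$ and $j$ with $2j+1>n$. Define compact sets by $Y_{-1}=Ty$ and $Y_i=\sigma(Y_{i-1}\times Y_{i-1}\times[0,1])$. We claim that every $h\in T$ of prime order $p$ fixes a point of $Y_j$. This suffices, since in the case of a circle an accumulation point of these fixed points, as $p\to\infty$, is fixed by $T$.

Let $h$ act on $S^{2i+1}\subset\mathbb C^{i+1}$ by $\zeta=e^{2\pi\sqrt{-1}/p}$. Concatenating the paths $\sigma(h^ly,h^{l+1}y,\cdot)$ gives an equivariant Lipschitz map $Q_0\colon S^1\to Y_0$. Let $\chi\colon[0,\pi/2]\to[0,1]$ be Lipschitz, equal to $0$ near $0$ and to $1$ near $\pi/2$. The formula
$$Q_i(u\cos t,u'\sin t)=\sigma(Q_{i-1}u,Q_0u',\chi(t)),\qquad u\in S^{2i-1},\ u'\in S^1,$$
defines equivariant Lipschitz maps $Q_i\colon S^{2i+1}\to Y_i$.

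Suppose that $h$ fixes no point in the image of $Q_j$. For $w$ in this image and small $\epsilon$, the function
$$x\mapsto\sum_{l=0}^{p-1}\zeta^l\max\{0,\epsilon-d(x,h^lw)\}$$
is equivariant, Lipschitz and nonzero at $w$. Finitely many such functions form a map $f\colon W\to\mathbb C^M$ with $0\notin fQ_j(S^{2j+1})$.

The compact set $fQ_j(S^{2j+1})$ is covered by $O(\epsilon^{-2j-1})$ balls of radius $\epsilon$ centred in it. Among complex linear maps $A\colon\mathbb C^M\to\mathbb C^{j+1}$ of norm at most $1$, those with a zero in a given ball have measure $O(\epsilon^{2j+2})$. Hence $AfQ_j$ is nowhere zero for some $A$.

After normalization, $AfQ_j$ is an equivariant self-map of $S^{2j+1}$. Such a map has degree $1$ modulo $p$ [Do], so it is onto. In suitable charts this gives Lemma 1.1(a) in dimension $2j+1>n$, a contradiction. ∎

**Proposition 2.2.** *Let $(\phi_t)_{t\in\mathbb R}$ be a continuous isometric flow on a convex set $W$. Then the points $y$ for which $t\mapsto\phi_ty$ is Lipschitz are dense in $W$.*

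*Proof.* We may assume that $W$ has more than one point. All sufficiently small open balls of $W$ about a given point have the same rank $k\ge1$. In such a ball take $Q,F$ as in Lemma 1.1(b), with $F$ extended to a bounded Lipschitz map on $W$.

Replace $F$ by $t_0^{-1}\int_0^{t_0}F\circ\phi_t\,dt$ with $t_0$ small. Then $|FQz-z|\le1/4$ and $\sup|F\circ\phi_t-F|=O(|t|)$. By Lemma 1.4 there are points $y,y'$ in the ball and a constant $V$ with $d(y',\phi_ty)\le Vt$ for a sequence of times $t\downarrow0$. Continuity forces $y=y'$. The inequality passes to positive multiples of these times, and then by continuity to all $t>0$. ∎

The orbits that arise from $G$ need not be precompact. The next lemma finds one that is.

**Lemma 2.3.** *Let $A_m\le G$ be abelian, and let $S_m\subset A_m$ be finite and nonempty with $|S_mS_m|\le2|S_m|$. Suppose $R_m\to\infty$ and $|a|_{x_m}\le R_m$ for $a\in S_m$. Let $\Gamma\le\prod A_m$ be a subgroup each of whose elements $(h_m)$ has $h_m\in S_m$ for almost all $m$.*

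*Then, in the cone defined by $x_m$ and $R_m$, the group $\Gamma$ fixes a point $(y_m)$ such that, for some constant $c$,*
$$|a|_{y_m}\le c\,|a|_{x_m}\qquad\text{for all }a\in A_m.\tag{2.1}$$

*Proof.* Let $W_c$ be the set of points with a representative satisfying (2.1). It is closed and $\Gamma$-invariant, and $W_\infty=\bigcup_cW_c$ is convex.

For $(a_1,\dots,a_{n+1})\in S_m^{n+1}$, interpolate the points $a_1^{e_1}\cdots a_{n+1}^{e_{n+1}}x_m$, $e_i\in\{0,1\}$, over $[0,1]^{n+1}$. The face $z_j=0$ does not depend on $a_j$, and the face $z_j=1$ is its $a_j$-translate. There are $\epsilon_m\to0$ such that each of these cubes has two opposite faces at distance at most $\epsilon_mR_m$. Otherwise a limit cube would satisfy Lemma 1.1(c) with $k=n+1$.

Select the most frequent index $j$, and then the best values of the $a_i$ with $i\ne j$. This gives a face $P_m\colon[0,1]^n\to G$ such that, for at least $|S_m|/(n+1)$ elements $a\in S_m$, there are $s_a,t_a$ with
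$$d(aP_m(s_a),P_m(t_a))\le\epsilon_mR_m.$$
By compactness there is $(s,t)\in[0,1]^{2n}$ every neighbourhood of which contains $(s_a,t_a)$ for a positive limiting proportion of the $a\in S_m$. So for every $\epsilon>0$ the sets
$$T_m=\{a\in S_m: d(aP_m(s),P_m(t))\le\epsilon R_m\}$$
satisfy $\mu=\lim|T_m|/|S_m|>0$.

The point $y=(P_m(t))$ lies in $W_\infty$ by (1.3). Suppose $h^1,\dots,h^l\in\Gamma$ and the points $h^iy$ are pairwise more than $2\epsilon$ apart. Then the sets $h^i_mT_m\subset S_mS_m$ are disjoint for almost all $m$, so $l\le2/\mu$. Thus $\Gamma y$ is totally bounded.

The Hausdorff completion $T$ of $\Gamma$ for the invariant pseudometric $d(hy,h'y)$ is therefore a compact abelian group. Let $W$ consist of those $w\in W_\infty$ for which $|h|_w\le c_w|h|_y$ on $\Gamma$, for some constant $c_w$. This set is convex and contains $y$. Since the sets $W_c$ are complete and $\Gamma$ is abelian, the action on $W$ extends continuously to $T$. Proposition 2.1 gives the fixed point. ∎

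**Corollary 2.4.** *The finite abelian subgroups of $G$ fall into finitely many conjugacy classes.*

*Proof.* Otherwise there are such subgroups $A_m$ whose least orbit diameter $R_m$ tends to infinity. Lemma 2.3, with $S_m=A_m$ and $\Gamma=\prod A_m$, produces orbits of diameter $o(R_m)$, a contradiction. ∎

**Definition.** A point $x\in G$ is **$(v,\rho)$-good** for $g$ if $|g^i|_x\le v|i|+\rho$ for all $i\in\mathbb Z$.

A point within distance $e$ of a $(v,\rho)$-good point is $(v,\rho+2e)$-good. By subadditivity, for an integer $M\ge1$,
$$|g^i|_x\le vi+\rho\ \text{ for }0\le i\le M\quad\Longrightarrow\quad x\text{ is }(v+\rho/M,\rho)\text{-good}.\tag{2.2}$$

**Lemma 2.5.** *There is $N\ge2$, independent of $g$, with the following property. If $x$ is $(v,\rho)$-good, $v>0$ and $\rho\ge N$, then some $(Nv,\rho/2)$-good point $y$ satisfies $d(x,y)\le N\rho$ and $|g|_y\le N|g|_x$.*

*Proof.* Suppose $g_m,x_m,v_m,\rho_m$ is a counterexample for $N=m$. Then $\rho_m/v_m>m-1$, since otherwise $y=x_m$ would do. Apply Lemma 2.3 with
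$$A_m=\langle g_m\rangle,\qquad S_m=\{g_m^i:|i|\le\rho_m/v_m\},\qquad R_m=2\rho_m,$$
and with $\Gamma$ the group of sequences $(g_m^{i_m})$ such that $i_m=o(\rho_m/v_m)$.

Put $M_m=\lceil\rho_m/(mv_m)\rceil=o(\rho_m/v_m)$. The fixed point $(y_m)$ satisfies $\max_{0\le i\le M_m}|g_m^i|_{y_m}=o(\rho_m)$. By (2.2), $y_m$ is $(mv_m,\rho_m/2)$-good for almost all $m$. The other two requirements also hold for almost all $m$, a contradiction. ∎

**Proposition 2.6.** *Let $x_m$ be $(v_m,\rho_m)$-good for $g_m$, where $v_m\ge1$ and $\rho_m/v_m\to\infty$. Then there are a constant $\Lambda$ and $(\Lambda v_m,o(\rho_m))$-good points $y_m$ such that, for almost all $m$,*
$$d(x_m,y_m)\le3N\rho_m,\qquad |g_m|_{y_m}\le\Lambda\sqrt m\,|g_m|_{x_m}.$$

*Proof.* Choose $j_m\to\infty$ with $N^{j_m}\le\sqrt m$ and $2^{-j_m}\rho_m\ge N$, and apply Lemma 2.5 $j_m$ times. The resulting point $x'_m$ lies within $2N\rho_m$ of $x_m$. For each fixed $j$, comparison with the $j$-th point of the construction shows that $x'_m$ is $(N^jv_m,(1+4N)2^{-j}\rho_m)$-good.

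Pass to the cone with scale $\rho_m$, and put $x'=(x'_m)$. Consider the isometries $h=(g_m^{i_m})$ for which $t=\lim i_mv_m/\rho_m$ is finite. They satisfy
$$|h|_{x'}\le N^j|t|+(1+4N)2^{-j}\qquad\text{for all }j.$$
Let $W$ consist of the points $y$ which have a representative with $|g_m|_{y_m}=O(\sqrt m\,|g_m|_{x_m})$ and which satisfy $|h|_y\le c_y|h|_{x'}$ for all these $h$, for some constant $c_y$. This set is convex, invariant, and contains $x'$. On it $h$ depends only on $t$, and we obtain a continuous flow.

By Proposition 2.2 some $y\in W$ with $d(y,x')<N$ has a Lipschitz orbit. Thus $|g_m^i|_{y_m}\le\Lambda'v_mi+o(\rho_m)$ for some $\Lambda'$, uniformly for $0\le i\le\lceil\rho_m/v_m\rceil$. Now apply (2.2). ∎

## 3. Frames and descent through the scales

The constant $\Lambda$ in Proposition 2.6 is not controlled. We regain control by applying that proposition to a whole cube of points and then using Lemma 1.3.

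**Definition.** Fix $g\in G$, $k\ge0$ and $0<\eta\le1/2$. A **$(k,\eta)$-frame of size $r$ and speed $v$** is a map $Q\colon[-r,r]^k\to G$, where $r\ge1/\eta$, whose values are $(v,\eta r)$-good and which satisfies
$$|z-z'|-\eta r\le d(Qz,Qz')\le k|z-z'|+\eta r.\tag{3.1}$$
A map $F\colon G\to\mathbb R^k$ is **$v$-slow** if it is $1$-Lipschitz and $|F(gx)-F(x)|\le v$ for all $x$.

A frame of speed $v$ is also a frame of any larger speed. A $(0,\eta)$-frame is a single good point.

**Lemma 3.1.** (a) *There is $\eta_0>0$ such that no $g$ has an $(n+1,\eta)$-frame with $\eta\le\eta_0$.*

(b) *For each frame $Q$ as above there is a $v$-slow map $F$ with $|FQz-z|\le2\eta r$ for all $z$.*

*Proof.* If (a) failed, some cone would contain a bi-Lipschitz $(n+1)$-cube. For (b), put
$$F_j(x)=\inf_{z,i}\big(z_j+d(g^ix,Qz)+v|i|\big).$$
This map is $v$-slow, and $F_j(Qz')\le z'_j$. The lower bound follows from $d(g^iQz',Qz)+v|i|\ge|z-z'|-2\eta r$. ∎

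In the next proposition it is essential that $C$ and $\kappa$ do not depend on $\eta$.

**Proposition 3.2.** *There are constants $C\ge2$ and $0<\kappa<1$ such that for every $\eta\in(0,1/2]$ there is $B\ge C$ with the following property.*

*Let $g\in G$, $0\le k\le n$, $v\ge1$ and $Bv\le\rho\le\kappa s$. Let $F\colon G\to\mathbb R^k$ be $v$-slow. Let $Q\colon[-s,s]^k\to G$ have $(C^2v,\rho)$-good values and satisfy*
$$d(Qz,Qz')\le k|z-z'|+\kappa s,\qquad |FQz-z|\le\kappa s.$$
*Then there is a frame $Q^*$ of size at most $\rho$, whose values $y$ satisfy $|g|_y\le B\max_z|g|_{Qz}$, such that one of the following holds:*

(1) *$Q^*$ is a $(k+1,\eta)$-frame of speed $Bv$;*

(2) *$Q^*$ is a $(k,\eta)$-frame of speed $Cv$, and $d(Q^*(0),Q(0))\le Cs$.*

*Proof.* Let $L\ge1$ be a constant for (1.2) with $\lambda=n+1+6N$, valid for all $k\le n$. Choose $\kappa$ with $1/\kappa\in\mathbb N$ and $(2L+3N+2)\kappa\le1/4$. Let $L'\ge1$ bound the norm of $A^{-1}$ for all $k\times k$ matrices $A$, $k\le n$, of norm at most $L$ with $|\det A|\ge2^{-k}$. Put $C=LL'+2L+3N$.

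Fix $\eta$, and suppose that for each $m$ there is a counterexample with $B=m$. We index its data by $m$ and may assume that $k$ is constant. Put $D_m=\max_z|g_m|_{Q_mz}$.

Divide $[-s_m,s_m]^k$ by a grid of mesh $\kappa s_m$. The number of vertices does not depend on $m$. Apply Proposition 2.6 to the value of $Q_m$ at each vertex, which moves it by at most $3N\kappa s_m$, and interpolate the new points. We obtain maps $P_m$ satisfying (1.2) and
$$|F_mP_mz-z|\le s_m/4,\qquad d(P_mz,Q_m(0))\le Cs_m.$$
By (1.3) there are a constant $\Lambda$ and numbers $\rho'_m=o(\rho_m)$ such that every value $y$ of $P_m$ is $(\Lambda v_m,\rho'_m)$-good and has $|g_m|_y\le\Lambda\sqrt m\,D_m$.

Choose $R_m$ with $v_m+\rho'_m=o(R_m)$, $R_m=o(\rho_m)$ and $s_m/R_m\in\mathbb N$. By (1.2), $F_mP_m$ lies within distance $L$ of a Lipschitz map. By Brouwer's theorem the image of that map contains $[-s_m/2,s_m/2]^k$. Cut the domain into $(2s_m/R_m)^k$ cubes of side $R_m$. One of them has image of measure at least $(R_m/2)^k$.

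Restrict to this cube, subtract a constant from $F_m$, rescale by $R_m$, and pass to the limit. This gives an $L$-Lipschitz map $P$ from $[0,1]^k$ to a cone, and a $1$-Lipschitz map $F$ from the cone to $\mathbb R^k$. The image of $\Phi=FP$ has measure at least $2^{-k}$, because each of its neighbourhoods contains almost all the rescaled images.

Let $W$ be the set of points represented by $(O(v_m),o(R_m))$-good points $y_m$ with $|g_m|_{y_m}=O(\sqrt m\,D_m)$. It is convex and contains the image of $P$. It carries a well-defined isometric flow $\phi_t=(g_m^{i_m})$, where $\lim i_mv_m/R_m=t$. We have
$$|\phi_t|_{Pz}\le\Lambda|t|,\qquad |F\circ\phi_t-F|\le|t|.$$

We will use the following consequence of (1.4). Suppose that a Lipschitz map of an $l$-cube satisfies (1.4) at an interior point $z_0$, and that its composition with some Lipschitz map to $\mathbb R^l$ has an invertible derivative there. Then $\|\cdot\|$ is a norm. In coordinates $u$ centred at $z_0$ and given by an Auerbach basis, $|u|\le\|u\|\le l|u|$. So for small $r$ the restriction to $\{|u|\le r\}$ satisfies (3.1), with $l$ in place of $k$ and $\eta/4$ in place of $\eta$. Call this restriction a *small cube at $z_0$*.

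*Case 1: $W$ has rank at least $k+1$.*

Then $W$ contains a small cube of dimension $k+1$. Approximate it by a map with finitely many values, and choose representatives of these values as in the definition of $W$. For almost all $m$ we get a $(k+1,\eta)$-frame of size $rR_m\le\rho_m$ and speed $O(v_m)$, on which the displacement of $g_m$ is $O(\sqrt m\,D_m)$. This is conclusion (1) with $B=m$, a contradiction.

*Case 2: $W$ has rank at most $k$.*

Suppose first that $k\ge1$. By the area formula there is an interior point $z_0$ at which $P$ satisfies (1.4) and $\Phi$ has a derivative $A$ with $|\det A|\ge2^{-k}$. We claim that, as $\epsilon\to0$,
$$|\phi_t|_{Pz}\le LL'|t|+o(\epsilon)\qquad\text{uniformly for }|z-z_0|\le\epsilon,\ |t|\le\epsilon.\tag{3.2}$$

Let $\Delta$ be the cube of radius $(2+L'K\Lambda)\epsilon$ about $z_0$, and put $w=\Phi z$. On $\partial\Delta$ we have $|\Phi-w|\ge(K\Lambda+1/L')\epsilon-o(\epsilon)$, and $\deg(\Phi,\Delta,w)=\pm1$. The $\sigma$-homotopy from $P$ to $\phi_tP$ stays in $W$ and moves points by at most $K\Lambda\epsilon$. So Lemma 1.3 gives $z_1,z_2\in\Delta$ with
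$$\Phi z_1=\Phi z,\qquad Pz_1=\phi_tPz_2.$$
The first equality gives $|z_1-z|=o(\epsilon)$. The second gives $|\Phi z_1-\Phi z_2|\le|t|$, and hence $|z_1-z_2|\le L'|t|+o(\epsilon)$. Since $|\phi_t|_{Pz_1}=d(Pz_1,Pz_2)$, the claim follows.

If $k=0$, then $W$ is a point and (3.2) is trivial.

Take a small cube of $P$ at $z_0$, with $r$ so small that $|\phi_t|\le LL'|t|+\eta r/4$ on it for $|t|\le r$. Let $Q^*_m$ be the corresponding restriction of $P_m$, parametrized by $[-r_m,r_m]^k$ with $r_m=rR_m$. For almost all $m$ it satisfies (3.1), and its values $y$ satisfy
$$|g_m^i|_y\le LL'v_mi+\eta r_m\qquad(0\le i\le\lceil r_m/v_m\rceil).$$
By (2.2) it is a frame of speed $(LL'+1)v_m\le Cv_m$. Its size is at most $\rho_m$, and it inherits the remaining bounds from $P_m$. This is conclusion (2), again a contradiction. ∎

Direct iteration of Proposition 3.2 would cost a factor $C$ at every scale. However, a sufficiently accurate frame allows the same slow map $F$ to be used many times, and each use resets the speed to $Cv$.

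Put $\beta=2+(4+4C)/\kappa$. Given an integer $J\ge2$, fix
$$\eta=\min\{\eta_0,\beta^{-J-1}\}$$
and take $B$ from Proposition 3.2. Define $U_0=0$ and $U_{c+1}=J(U_c+1)$, so that $U_c\ge J^c$ for $c\ge1$.

**Proposition 3.3.** *Let $Q$ be a $(k,\eta)$-frame of size $r$ and speed $v\ge1$, with $k\le n$. Let $c\ge0$ be an integer and put $V=BC^cv$. Suppose that there is no $(k+1,\eta)$-frame of speed $V$ and size at most $r$. Then within distance $r$ of $Q(0)$ there is a point which is*
$$\big(Cv,\ \max\{2^{-U_c}\eta r,\,V\}\big)\text{-good}.$$

*Proof.* We use induction on $c$. If $c=0$ or $\eta r\le V$, the point $Q(0)$ will do. Assume the statement for $c$, and consider $c+1$, with $V=BC^{c+1}v<\eta r$. Take $F$ from Lemma 3.1(b) and put
$$e_j=\beta^j\eta r,\qquad \rho_j=\max\{2^{-j(U_c+1)}\eta r,\,V\}.$$
For $j=0,\dots,J$ and $|z|\le r-e_j$ we construct a $(C^2v,\rho_j)$-good point $y_j(z)$ within distance $e_j$ of $Qz$. We begin with $y_0=Q$.

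Suppose $y_j$ is defined and $|z|\le r-e_{j+1}$. Put $s=4e_j/\kappa$. The map $u\mapsto y_j(z+u)$ is defined on $[-s,s]^k$. Together with the slow map $F-z$ it satisfies the hypotheses of Proposition 3.2, since
$$\eta r+2e_j\le\kappa s,\qquad 2\eta r+e_j\le\kappa s,\qquad Bv\le\rho_j\le\kappa s.$$
Conclusion (1) is excluded by assumption. So there is a $(k,\eta)$-frame $Q^*$ of speed $Cv$ and size $r^*\le\rho_j\le e_j$, with $d(Q^*(0),Qz)\le e_j+Cs$.

If $j<J$, apply the inductive hypothesis to $Q^*$. This is allowed because $BC^c(Cv)=V$ and $r^*\le r$. Since $2^{-U_c}\eta r^*\le2^{-U_c-1}\rho_j$, we get a $(C^2v,\rho_{j+1})$-good point. It lies within $2e_j+Cs\le e_{j+1}$ of $Qz$, and we call it $y_{j+1}(z)$.

If $j=J$, take $z=0$, which is allowed because $e_{J+1}\le r$. Then $Q^*(0)$ is $(Cv,\rho_J)$-good and lies within $r$ of $Q(0)$. This is the statement for $c+1$. ∎

## 4. Translation numbers

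We keep the constants $J,\eta,B$ of section 3. So far we have not used that balls in $G$ are finite, except in Proposition 1.2 and Corollary 2.4. It enters now through the standard centralizer argument of [GS] and [AB].

**Lemma 4.1.** *Suppose $|g|_x,|g|_y\le D$, and put $E(D)=2K(|X|+1)^{KD}$. If $x$ is $(v,\rho)$-good, then $y$ is $(v,\rho+2E(D))$-good.*

*Proof.* Let $Z$ be the centralizer of $g$. Consider chains $x_0,\dots,x_l=y$ with $x_0\in Zx$, with steps at most $2K$, and with all $|g|_{x_i}\le KD$. Such chains exist by (1.1). Take a shortest one.

Suppose $x_i^{-1}gx_i=x_j^{-1}gx_j$ with $i<j$. Then $z=x_jx_i^{-1}\in Z$, and $zx_0,\dots,zx_i,x_{j+1},\dots,x_l$ is a shorter chain. So these conjugates are distinct elements of the ball of radius $KD$, and $d(x_0,y)\le E(D)$. Finally, $x_0$ is $(v,\rho)$-good because $x_0\in Zx$. ∎

**Lemma 4.2.** *There is $a\ge1$ such that every $g\ne1$ has a $\big(B^{n+1}(\tau(g)+1),\,2^{a\delta(g)}\big)$-good point.*

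*Proof.* Put $\delta=\delta(g)$ and $v=\tau(g)+1\le2\delta$. Since $v>\tau(g)$, a point $x$ with $|g|_x=\delta$ is a $(0,\eta)$-frame of speed $v$ and some large size.

Let $k\le n+1$ be maximal such that there is a $(k,\eta)$-frame $Q$ of speed $v_k=B^kv$ on which the displacement of $g$ is at most $B^k\delta$. By Lemma 3.1(a), $k\le n$. Let $r$ be the size of $Q$, and put
$$E=E(B^{n+1}\delta),\qquad \rho_0=\max\{Bv_k,4E\}.$$
Let $\rho\ge\rho_0$ be least such that all values of $Q$ are $(Cv_k,\rho)$-good.

Suppose $\rho>\rho_0$. Then $\rho\le\eta r$. Since $2\eta\le\kappa$, Proposition 3.2 applies with $s=r$ and with $F$ from Lemma 3.1(b). Conclusion (1) contradicts the maximality of $k$. Conclusion (2) gives a $(Cv_k,\rho/2)$-good point with displacement at most $B^{n+1}\delta$. By Lemma 4.1 all values of $Q$ are then $(Cv_k,\rho/2+2E)$-good. As $\rho/2+2E<\rho$, this contradicts the choice of $\rho$.

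Hence $Q(0)$ is $(Cv_k,\rho_0)$-good. We have $Cv_k\le B^{n+1}v$, and $\rho_0\le2^{a\delta}$ for some $a$ independent of $g$. ∎

*Proof of Theorem 0.2.* Let $g\ne1$ and $\delta=\delta(g)$. Let $c\ge1$ be the least integer with $J^c\ge a\delta$. Then
$$U_c\ge a\delta,\qquad C^c\le C(a\delta)^\theta,\qquad\text{where }\theta=\frac{\log C}{\log J}.$$
Put $r_0=2^{a\delta}/\eta$ and $w_k=(BC^c)^kB^{n+1}(\tau(g)+1)$. Lemma 4.2 provides a $(0,\eta)$-frame of speed $w_0$ and size $r_0$.

Let $k\le n+1$ be maximal such that there is a $(k,\eta)$-frame of speed $w_k$ and size at most $r_0$. Again $k\le n$, and Proposition 3.3 applies with $V=w_{k+1}$. Since $2^{-U_c}\eta r_0\le1$, it gives a $(Cw_k,w_{k+1})$-good point. Therefore
$$\delta\le Cw_k+w_{k+1}\le2w_{n+1}\le C'\,\delta^{(n+1)\theta}(\tau(g)+1),$$
where $C'$ depends on $J$ but not on $g$.

The constant $C$ does not depend on $J$. So we may choose $J$ with $1-(n+1)\theta\ge1/(1+\varepsilon)$, and the theorem follows. ∎

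*Proof of Theorem 0.1 and Corollary 0.3.* Elements of infinite order have $\tau>0$, because cyclic subgroups are undistorted. By Theorem 0.2, all conjugacy classes with $\tau\le r$ meet one finite ball. The statement about dimensions is Proposition 1.2. The corollary follows, since torsion elements have $\tau=0$. ∎

Let $\tau_0>0$ be a lower bound for $\tau$ on elements of infinite order.

*Proof of Corollary 0.4.* Let $A\le G$ be abelian. Its torsion subgroup $T$ is finite by Corollary 2.4. A subgroup $\mathbb Z^k$ is undistorted and so gives a bi-Lipschitz copy of $\mathbb R^k$ in a cone. Hence $A\otimes\mathbb R$ has dimension at most $n$.

The function $\tau$ is subadditive and homogeneous on $A$, so it induces a seminorm on $A\otimes\mathbb R$. Nonzero elements of $A/T$ have seminorm at least $\tau_0$. Thus $A/T$ is discrete in $A\otimes\mathbb R$, and $A$ is finitely generated.

By Mal'cev's theorem, a solvable group whose abelian subgroups are all finitely generated is polycyclic (see [Se]). Polycyclic subgroups of $G$ are virtually abelian. ∎

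*Proof of Corollary 0.5.* If $x^j=w$, then $\tau(x)\le l_X(w)$. By Theorem 0.2 with $\varepsilon=1$, the element $x$ has a conjugate $u$ of length at most $C_1(l_X(w)+1)^2$. It is therefore enough to test, for these finitely many $u$, whether $u^j$ is conjugate to $w$. If $w$ has infinite order, only exponents $j\le l_X(w)/\tau_0$ can occur. ∎

## 5. Open questions

**Question 1.** Does every semihyperbolic group, or at least every biautomatic group, have finite asymptotic rank?

A positive answer would remove the hypothesis from Theorem 0.1. The rank bound cannot be dropped from Proposition 2.1 for general metric spaces. Consider the measurable functions $[0,1]\to\{\pm1\}$ with the $L^1$ metric. Join $f$ to $f'$, at constant speed, by overwriting $f$ with $f'$ from left to right. These paths satisfy (1.1) without the additive term. They are equivariant under $f\mapsto-f$, which has no fixed point.

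**Question 2.** Does Theorem 0.2 hold with $\varepsilon=0$?

This is so for CAT(0) groups. In our argument the only loss is the factor $C^c$ in Proposition 3.3.
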